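# Two small factors suffice: an instance-optimal two-sided preconditioner

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shampoo was designed to obtain the benefit of an $mn\times mn$ preconditioner from an $m\times m$ factor and an $n\times n$ factor. Yet the best known guarantees in the spectral-norm geometry use only one factor. We give a closed-form two-factor algorithm with no hyperparameters. On every gradient sequence, its regret over the spectral-norm ball is less than $9$ times the empirical Rademacher complexity of that sequence. It therefore matches, up to this constant, the guarantee of the best full-matrix preconditioner chosen in hindsight. Classical Shampoo, with any exponents, step size and damping, can be worse by a factor of order $d^{1/4}$ on $d\times d$ matrices, and one-sided Shampoo by order $d^{1/2}$. We derive dimension-free convex and nonconvex rates. We also deduce that the trace class has the UMD$^-$ and decoupling properties.

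## 1. Introduction

Li, Dong and Lin [1] prove a nonconvex convergence rate for AdamW-style Shampoo. Their rate is the same for one-sided and two-sided preconditioning. It depends on a lower bound for the preconditioners, and it is at best comparable to the rate of SGD. Experiments favour two-sided methods [3]. This leaves two questions that go back to the design of Shampoo [2]:

*Can two factors provably do more than one? Can they do as much as a full matrix?*

We answer both positively, with a new way to update and apply the factors.

**Notation.** Matrices are real, $\langle X,Y\rangle=\operatorname{tr}X^\top Y$, $\|\cdot\|$ is the spectral norm and $\|\cdot\|_*$ is the nuclear norm. We write $[X\ Y]$ and $[X;Y]$ for horizontal and vertical concatenation. Let $\mathcal B=\{X\in\mathbb R^{m\times n}:\|X\|\le1\}$. For a positive definite operator $H$ on $\mathbb R^{m\times n}$, that is, a full $mn\times mn$ preconditioner, put
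$$\|X\|_H^2=\langle X,HX\rangle,\qquad \Lambda(H)=\max_{X\in\mathcal B}\|X\|_H^2 .$$

In round $t$ a learner plays $X_t\in\mathcal B$ and then sees $G_t$. Its regret is
$$\operatorname{Reg}_T=\max_{X\in\mathcal B}\sum_{t\le T}\langle G_t,X_t-X\rangle=\sum_{t\le T}\langle G_t,X_t\rangle+\Big\|\sum_{t\le T}G_t\Big\|_* .$$

### Best previous results

Let $L_T=\sum_tG_tG_t^\top$ and $R_T=\sum_tG_t^\top G_t$.

- One-sided Shampoo has regret $O(\operatorname{tr}L_T^{1/2})$, or $O(\operatorname{tr}R_T^{1/2})$ if the other side is used (Xie et al. [4], An et al. [5]). Jiang, Mhammedi, Mohri and Mokhtari [6] identify this as the strongest known guarantee and give projection-free methods with the same leading term. Accelerated one-sided methods appear in [7, 8].
- For two-sided Shampoo, [6] improves the bound of [2]. The improved bound is still at least $(\operatorname{tr}L_T^{1/2}\operatorname{tr}R_T^{1/2})^{1/2}$, so it never beats the better one-sided bound.
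- Foster, Rakhlin and Sridharan [9] identify the ideal benchmark, the empirical Rademacher complexity
$$\operatorname{Rad}(G)=\mathbb E_\epsilon\Big\|\sum_t\epsilon_tG_t\Big\|_* ,$$
where the $\epsilon_t$ are independent uniform signs. For $d\times d$ matrices their theory reaches it up to a factor $O(\log^2d)$. This requires a Burkholder function for which they know no efficient construction.

### What is new

Define a norm on sequences of matrices by
$$\rho(G_1,\dots,G_T)=\min_{G_t=P_t+Q_t}\Big\{\operatorname{tr}\Big(\sum_tP_tP_t^\top\Big)^{1/2}+\operatorname{tr}\Big(\sum_tQ_t^\top Q_t\Big)^{1/2}\Big\}.$$
It is the cost of the best division, made in hindsight, of every gradient between a left factor and a right factor. Clearly $\rho\le\min(\operatorname{tr}L_T^{1/2},\operatorname{tr}R_T^{1/2})$.

1. Our algorithm has regret at most $5\rho$ on every sequence (Theorem 1). There is no logarithm, additive term, damping or bound on the gradients.
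2. Up to the factor $5\sqrt3$, this dominates every sign-invariant regret bound of every algorithm (Corollary 2).
3. The actual regret of classical Shampoo is polynomially larger on some sequences, however it is tuned (Theorem 3).
4. In stochastic optimization, the method adapts to arbitrary full-matrix curvature and noise. It also has an undamped form that converges with any weight decay (Theorems 4–6).
5. The trace class has the UMD$^-$ and decoupling properties (Theorem 7).

## 2. The algorithm and the main theorem

For positive semidefinite $A\in\mathbb R^{m\times m}$ and $B\in\mathbb R^{n\times n}$, and for $S\in\mathbb R^{m\times n}$, let
$$N=N(A,S,B)=\begin{pmatrix}A&S\\0&B\end{pmatrix}.$$
Let $N=U\Sigma V^\top$ be a compact singular value decomposition. With subscripts denoting blocks, define
$$\operatorname{Dir}(A,S,B)=(UV^\top)_{12},\qquad \operatorname{Upd}(A,S,B)=\big((U\Sigma U^\top)_{11},\ (V\Sigma V^\top)_{22}\big).$$
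Both are zero if $N=0$. Note that $\operatorname{Dir}(A,S,B)\in\mathcal B$.

The algorithm may use a guess $\hat G_t$ of the next gradient, as in optimistic online learning [14]. The basic version takes $\hat G_t=0$.

> **Triangular polar method.** Start from $A_0=0$, $B_0=0$, $S_0=0$. In round $t$:
> 1. Play $X_t=-\operatorname{Dir}(A_{t-1},\,S_{t-1}+\hat G_t,\,B_{t-1})$.
> 2. Observe $G_t$ and set $S_t=S_{t-1}+G_t$.
> 3. Set $(A_t,B_t)=\operatorname{Upd}(A_{t-1},\,G_t-\hat G_t,\,B_{t-1})$.

It uses $O(m^2+n^2)$ memory and two decompositions of size $m+n$ per round. These are the orders of cost of Shampoo when its matrix roots are recomputed each round.

Three special cases explain the formulas.

- If $A=B=0$, then $\operatorname{Dir}$ is the polar factor of $S$, as in Muon [20].
- If $B=0$, the new left factor is $(A^2+SS^\top)^{1/2}$, as in one-sided Shampoo, and $\operatorname{Dir}$ is the augmented-matrix rule of [6].
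- If $A,B\succ0$, then to first order in $S$ the direction $Y$ solves $AY+YB=S$. So the factors act as a Kronecker *sum*. A different Kronecker-sum method, built from Shampoo's statistics, appears in [21].

**Theorem 1.** For all $m,n,T$ and all sequences $G_t,\hat G_t$,
$$\operatorname{Reg}_T\le5\,\rho(G_1-\hat G_1,\dots,G_T-\hat G_T).$$

To interpret the bound we use the noncommutative Khintchine inequality of Lust-Piquard and Pisier [10], with the constant of Haagerup and Musat [11]:
$$\operatorname{Rad}(G)\le\rho(G)\le\sqrt3\,\operatorname{Rad}(G).\tag{1}$$
It is stated there for square complex matrices. Padding with zeros and taking real parts of a splitting gives our case.

Since $\|Z\|_*=\max_{X\in\mathcal B}\langle Z,X\rangle\le\Lambda(H)^{1/2}\|Z\|_{H^{-1}}$, inequality (1) and Jensen's inequality give, for every $H\succ0$,
$$\rho(G)\le\Big(3\Lambda(H)\sum_t\|G_t\|_{H^{-1}}^2\Big)^{1/2}.\tag{2}$$

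**Corollary 2.** With $\hat G_t=0$, the following hold on every sequence.

**(a)** $\operatorname{Reg}_T\le5\sqrt3\,\operatorname{Rad}(G)$.

**(b)** $\operatorname{Reg}_T\le5\sqrt3\,\inf_{H\succ0}\big(\Lambda(H)\sum_t\|G_t\|^2_{H^{-1}}\big)^{1/2}$.

**(c)** Suppose some algorithm, possibly randomized and of unlimited cost, has expected regret at most $b(G_1,\dots,G_T)$ on all sequences. If $b$ is unchanged by changing the signs of its arguments, then $\operatorname{Reg}_T\le5\sqrt3\,b(G_1,\dots,G_T)$.

*Proof.* Parts (a) and (b) follow from Theorem 1, (1) and (2). For (c), run the other algorithm on $(\epsilon_tG_t)$. Its play in round $t$ is independent of $\epsilon_t$, so its expected regret equals $\operatorname{Rad}(G)$. Hence $b(G)\ge\operatorname{Rad}(G)$. ∎

The infimum in (b) is the standard regret bound of projected gradient descent, with the full-matrix preconditioner and step size both chosen in hindsight. Part (c) covers every bound that depends only on the matrices $\operatorname{vec}(G_t)\operatorname{vec}(G_t)^\top$.

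## 3. Proof of Theorem 1

Define
$$\Phi(A,S,B)=\|N(A,S,B)\|_*,\qquad h(A,G,B)=\Phi(A,G,B)-\operatorname{tr}A-\operatorname{tr}B .$$
Then $0\le h(A,G,B)\le\|G\|_*$ and $\Phi(A,S,B)\ge\|S\|_*$. The function $\Phi(A,\cdot,B)$ is convex, and $\operatorname{Dir}(A,S,B)$ is a subgradient of it at $S$.

We show that each round adds at most $5h$ to the regret, and that the values of $h$ sum to at most $\rho$. The second step is modelled on the fact that a greedy matching is no larger than any vertex cover.

Write $\tau(C)=\operatorname{tr}C^{1/2}$ for $C\succeq0$. This function is concave, and $\|Z\|_*=\tau(ZZ^\top)=\tau(Z^\top Z)$.

### 3.1 Facts about the nuclear norm

**Lemma 1 (splitting).**
$$\Phi(A,S,B)=\min_{S=P+Q}\big\{\|[A\ P]\|_*+\|[Q;B]\|_*\big\}.$$

*Proof.* The triangle inequality gives "$\le$". For the converse we use Parrott's theorem [12]: if $\|[Y_1\ Y]\|\le1$ and $\|[Y;Y_2]\|\le1$, then there is a $Y_3$ such that $\begin{pmatrix}Y_1&Y\\Y_3&Y_2\end{pmatrix}$ has norm at most $1$.

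The minimum is attained, by coercivity. At a minimizer, the optimality condition gives subgradients $[Y_1\ Y]$ of $\|\cdot\|_*$ at $[A\ P]$ and $[Y;Y_2]$ at $[Q;B]$ with the same block $Y$. Both have norm at most $1$, and the minimum equals $\langle Y_1,A\rangle+\langle Y,S\rangle+\langle Y_2,B\rangle$. This is the inner product of $N(A,S,B)$ with Parrott's completion, so it is at most $\Phi(A,S,B)$. ∎

**Lemma 2 (submodularity).** For $C,D,E\succeq0$,
$$\tau(C+D+E)+\tau(C)\le\tau(C+D)+\tau(C+E).\tag{3}$$
For matrices of compatible sizes,
$$\|[X\ Z]\|_*+\|[Z;Y]\|_*\le\left\|\begin{pmatrix}X&Z\\0&Y\end{pmatrix}\right\|_*+\|Z\|_* .\tag{4}$$

*Proof.* From $\sqrt x=\frac1\pi\int_0^\infty\log(1+x/s^2)\,ds$ and the determinant lemma,
$$\tau(C+FF^\top)-\tau(C)=\frac1\pi\int_0^\infty\log\det\big(I+F^\top(s^2I+C)^{-1}F\big)\,ds .\tag{5}$$
The right side is nonincreasing in $C$, which proves (3).

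For (4), take $C=[Z;Y][Z;Y]^\top$ and $F=[X;0]$. Every positive definite block matrix $M$ satisfies $(M^{-1})_{11}\succeq(M_{11})^{-1}$. Therefore
$$F^\top(s^2I+C)^{-1}F\succeq X^\top(s^2I+ZZ^\top)^{-1}X .$$
Applying (5) to both sides gives
$$\tau(C+FF^\top)-\tau(C)\ge\tau(ZZ^\top+XX^\top)-\tau(ZZ^\top),$$
which is (4). ∎

The determinant inequality behind (4) is a case of the submodularity of cut functions in Gaussian relay networks [13].

### 3.2 The cost of one round

**Lemma 3.** If $Y=\operatorname{Dir}(A,S,B)$, then for every $G$,
$$\Phi(A,S+G,B)\le\Phi(A,S,B)+\langle Y,G\rangle+2h(A,G,B).$$

*Proof.* Take optimal splittings $S=S'+S''$ and $G=G'+G''$ in Lemma 1. Then
$$\Phi(A,S\pm G,B)\le\|[A\ \ S'\pm G']\|_*+\|[S''\pm G'';B]\|_* .$$
By concavity of $\tau$ and then (3), the average of the first term over the two signs is at most
$$\tau(A^2+S'S'^\top+G'G'^\top)\le\|[A\ S']\|_*+\|[A\ G']\|_*-\operatorname{tr}A .$$
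Treat the second term in the same way and add. This gives
$$\tfrac12\Phi(A,S+G,B)+\tfrac12\Phi(A,S-G,B)\le\Phi(A,S,B)+h(A,G,B).$$
Now use $\Phi(A,S-G,B)\ge\Phi(A,S,B)-\langle Y,G\rangle$. ∎

**Lemma 4.** Let $(A_+,B_+)=\operatorname{Upd}(A,G,B)$ and $h=h(A,G,B)$. Then $A_+\succeq A$, $B_+\succeq B$, and
$$\operatorname{tr}(A_+-A)+\operatorname{tr}(B_+-B)\le3h .$$
Consequently $\Phi(A_+,S,B_+)\le\Phi(A,S,B)+3h$ for every $S$.

*Proof.* Let $N=N(A,G,B)=U\Sigma V^\top$. Name the remaining diagonal blocks by
$$(NN^\top)^{1/2}=\begin{pmatrix}A_+&*\\ *&B_-\end{pmatrix},\qquad(N^\top N)^{1/2}=\begin{pmatrix}A_-&*\\ *&B_+\end{pmatrix}.\tag{6}$$
Squaring gives $A_-^2\preceq(N^\top N)_{11}=A^2$ and $B_-^2\preceq(NN^\top)_{22}=B^2$. The square root is operator monotone, so $A_-\preceq A$ and $B_-\preceq B$.

Since $(U-V)\Sigma(U-V)^\top\succeq0$, the sum of the two matrices in (6) dominates $N+N^\top$. Thus $A_++A_-\succeq2A$ and $B_++B_-\succeq2B$. It follows that $A_+\succeq A$ and $B_+\succeq B$.

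Put $O=UV^\top$ and $c=\langle O_{12},G\rangle$. The matrices in (6) equal $NO^\top$ and $O^\top N$. Hence
$$\operatorname{tr}A_+=\langle O_{11},A\rangle+c,\qquad\operatorname{tr}B_+=\langle O_{22},B\rangle+c .$$
Their sum is $\langle O,N\rangle+c=\|N\|_*+c$. So the total trace increment is $h+c$, and it remains to show $c\le2h$.

Take an optimal splitting $G=G'+G''$ in Lemma 1 and set
$$\psi(s)=\tau(A^2+sG'G'^\top)+\tau(B^2+sG''^\top G'').$$
This function is concave, with $\psi(1)=\|N\|_*$ and $\psi(1)-\psi(0)=h$. For $s>1$,
$$\|N\|_*+(\sqrt s-1)c\le\Phi(A,\sqrt s\,G,B)\le\psi(s)\le\|N\|_*+(s-1)h .$$
Divide the increments by $\sqrt s-1$ and let $s\downarrow1$ to get $c\le2h$.

The last assertion follows from the triangle inequality, because the nuclear norm of a positive semidefinite increment is its trace. ∎

### 3.3 Charging the costs to the best splitting

For a matrix $F$ with $m$ rows and a matrix $C$ with $n$ columns, possibly empty, define
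$$\gamma(F,C;A,B)=\|[F\ A]\|_*-\operatorname{tr}A+\|[B;C]\|_*-\operatorname{tr}B .$$

**Lemma 5.** Let $(A_+,B_+)=\operatorname{Upd}(A,G,B)$. For every splitting $G=P+Q$ and all $F,C$,
$$h(A,G,B)+\gamma(F,C;A_+,B_+)\le\gamma([F\ P],[Q;C];A,B).$$

*Proof.* Let $N=N(A,G,B)$, $\tilde F=[F;0]$ and $\tilde C=[0\ C]$. We bound the nuclear norm of
$$\Omega=\begin{pmatrix}\tilde F&N\\0&\tilde C\end{pmatrix}=\begin{pmatrix}F&A&G\\0&0&B\\0&0&C\end{pmatrix}$$
in two ways. The triangle inequality gives
$$\|\Omega\|_*\le\|[F\ A\ P]\|_*+\|[Q;B;C]\|_*=\gamma([F\ P],[Q;C];A,B)+\operatorname{tr}A+\operatorname{tr}B .\tag{7}$$

For the lower bound, note that $[\tilde F\ N]$ and $[\tilde F\ (NN^\top)^{1/2}]$ have the same row Gram matrix, and hence the same nuclear norm. The nuclear norm of a block matrix is at least the sum of the nuclear norms of its diagonal blocks, which may be rectangular. By (6),
$$\|[\tilde F\ N]\|_*\ge\|[F\ A_+]\|_*+\operatorname{tr}B_-=\|[F\ A_+]\|_*-\operatorname{tr}A_++\|N\|_* .$$
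In the same way,
$$\|[N;\tilde C]\|_*\ge\|[B_+;C]\|_*-\operatorname{tr}B_++\|N\|_* .$$
Inequality (4) now yields
$$\|\Omega\|_*\ge\|[\tilde F\ N]\|_*+\|[N;\tilde C]\|_*-\|N\|_*\ge\gamma(F,C;A_+,B_+)+\|N\|_* .$$
Compare this with (7). ∎

**Lemma 6.** Let $A_0=0$, $B_0=0$ and $(A_t,B_t)=\operatorname{Upd}(A_{t-1},Z_t,B_{t-1})$ for any sequence $Z_t$. Then
$$\sum_{t\le T}h(A_{t-1},Z_t,B_{t-1})\le\rho(Z_1,\dots,Z_T).$$

*Proof.* Fix a splitting $Z_t=P_t+Q_t$ that attains $\rho$, and put
$$\gamma_t=\gamma\big([P_{t+1}\ \cdots\ P_T],\,[Q_{t+1};\dots;Q_T];\,A_t,B_t\big).$$
Then $\gamma_0=\rho(Z)$ and $\gamma_T=0$. By Lemma 5, the $t$-th summand is at most $\gamma_{t-1}-\gamma_t$. ∎

### 3.4 Conclusion

Put $Z_t=G_t-\hat G_t$, $h_t=h(A_{t-1},Z_t,B_{t-1})$ and $\Phi_t=\Phi(A_t,S_t,B_t)$. Lemmas 4 and 3 give
$$\Phi_t\le\Phi(A_{t-1},S_{t-1}+\hat G_t,B_{t-1})-\langle X_t,Z_t\rangle+5h_t .$$
Since $-X_t$ is a subgradient at $S_{t-1}+\hat G_t$, the first term on the right is at most $\Phi_{t-1}-\langle X_t,\hat G_t\rangle$. Hence
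$$\Phi_t\le\Phi_{t-1}-\langle G_t,X_t\rangle+5h_t .$$
Sum over $t$, and use $\Phi_0=0$, $\Phi_T\ge\|S_T\|_*$ and Lemma 6. This proves Theorem 1. ∎

## 4. Classical Shampoo cannot match this

Fix exponents $a,b\ge0$, a step size $\eta>0$ and a damping $\delta>0$. Projected Shampoo starts at $X_1=0$ and sets
$$X_{t+1}=\arg\min_{X\in\mathcal B}\Big\{\langle G_t,X\rangle+\tfrac12\|X-X_t\|_{H_t}^2\Big\},\qquad H_tX=\eta^{-1}(L_t+\delta I)^aX(R_t+\delta I)^b .$$
This family contains the original method ($a=b=\frac14$), the variant $a=b=\frac12$, both one-sided methods and gradient descent.

**Theorem 3.** Let $m=n=d+1$ and let $T$ be a positive multiple of $6d$. There is a random sequence, not depending on $a,b,\eta,\delta$, on which:

- the triangular polar method always has regret at most $9\sqrt T$;
- projected Shampoo has expected regret at least $d^{1/4}\sqrt T/20$, for every choice of parameters;
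- if $a=0$ or $b=0$, its expected regret is at least $d^{1/2}\sqrt T/20$.

*Proof.* Write $T=6k$. Index rows and columns by $0,\dots,d$, and let $E_{ij}$ be the matrix units. All signs below are independent and uniform. There are three phases.

1. Present $2k$ pairs $(sE,-sE)$, with a fresh sign $s$ for each pair. Each of $E_{i0}$ and $E_{0i}$, for $1\le i\le d$, serves as $E$ in $k/d$ pairs, in a fixed order.
2. Present $k$ copies of $s'E_{00}$.
3. Present $k$ copies of $s''d^{-1}\sum_{i\ge1}E_{ii}$.

Put the terms $\pm E_{i0}$ into the $Q_t$ and all other terms into the $P_t$. This gives $\rho\le(\sqrt2+\sqrt3+1)\sqrt k$, and Theorem 1 gives the first claim.

On this sequence, $H_t$ multiplies each entry by a deterministic weight that is nondecreasing in $t$. At the end of phase 1, let $w_{00},w_{10},w_{01},w_{11}$ be the weights of entries $(0,0),(i,0),(0,j),(i,j)$, where $i,j\ge1$. The product form of $H_t$ forces
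$$w_{00}w_{11}=w_{10}w_{01}.\tag{8}$$

*Phase 1.* Let $J=\operatorname{diag}(1,-1,\dots,-1)$. The map $X\mapsto-JXJ$ preserves $\mathcal B$ and $\|\cdot\|_{H_t}$, and fixes each gradient of this phase. By uniqueness of the minimizer, it fixes each iterate. So
$$X_t=\begin{pmatrix}0&y^\top\\x&0\end{pmatrix},\qquad \|X_t\|=\max(\|x\|_2,\|y\|_2)\le1 .$$

A pair starting with $G_t=sE_{i0}$ has loss $\langle G_t,X_t-X_{t+1}\rangle$. Compare $X_{t+1}$ with the feasible point obtained by replacing $x$ with $(1-u)x-use_i$, where $u\in[0,1]$. This shows that the loss is at least $u(1+sx_i)-2u^2w_{10}$.

Take $u=\min(1,1/(4w_{10}))$ and average over $s$. The expected loss of the pair is at least $\frac18\min(1,1/w_{10})$. The pairs with $E_{0i}$ obey the same bound with $w_{01}$.

*Phases 2 and 3.* Since $\|S_T\|_*=2k$, the regret equals the loss in phase 1 plus the sum of the nonnegative terms $1+\langle G_t,X_t\rangle$ over these two phases.

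Consider either phase, with constant gradient $G$. Projection in the $H_t$-norm is nonexpansive, so
$$|\langle G,X_{t+1}-X_t\rangle|\le\|G\|^2_{H_t^{-1}}\le\kappa ,$$
where $\kappa=1/w_{00}$ in phase 2 and $\kappa=1/(dw_{11})$ in phase 3. The sign of $G$ is independent of the first iterate of the phase. So the phase contributes, in expectation, at least $\sum_{j=0}^{k-1}(1-j\kappa)_+\ge\frac12\min(k,1/\kappa)$.

Altogether,
$$\mathbb E\operatorname{Reg}_T\ge\frac18\min\Big\{k,\ \max\Big(\frac k{w_{10}},\frac k{w_{01}},w_{00},dw_{11}\Big)\Big\}.$$
By (8), the four numbers in the maximum have product $k^2d$, so one of them is at least $d^{1/4}\sqrt k$. If $b=0$, then $w_{10}=w_{11}$, so the first and last have product $kd$. The case $a=0$ is symmetric. Finally, use $k\ge d$ and $8\sqrt6<20$. ∎

## 5. Stochastic optimization

At a query point $W$, an oracle returns $g=\nabla f(W)+\xi$. We assume that for some $H_0\succ0$ with $\Lambda(H_0)\le1$, conditionally on the past and the query,
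$$\mathbb E\,\xi=0,\qquad\mathbb E\|\xi\|^2_{H_0^{-1}}\le\sigma^2 .\tag{N}$$
The operator $H_0$ is arbitrary and is not given to the algorithm.

The assumption of [1] is $\mathbb E\,\xi\xi^\top\preceq\Sigma_L$ and $\mathbb E\,\xi^\top\xi\preceq\Sigma_R$. It implies (N) for every $\sigma>\min(\operatorname{tr}\Sigma_L^{1/2},\operatorname{tr}\Sigma_R^{1/2})$. To see this, take $H_0X$ proportional to $(\Sigma_L+\delta I)^{1/2}X$ or to $X(\Sigma_R+\delta I)^{1/2}$, with $\delta$ small.

For deterministic weights $c_t$, orthogonality of martingale differences and (2) give
$$\mathbb E\Big\|\sum_tc_t\xi_t\Big\|_*\le\sigma\|c\|_2,\qquad\mathbb E\,\rho\big((c_t\xi_t)_t\big)\le\sqrt3\,\sigma\|c\|_2 .\tag{9}$$

The proofs below combine Theorem 1 with known reductions: anytime online-to-batch conversion [15], discounted regret [17] and online-to-nonconvex conversion [16]. We write $\nabla_t=\nabla f(W_t)$.

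### 5.1 Convex problems

Query $g_0$ at $W_0=0$. In round $t$, give the algorithm the guess $\hat G_t=tg_{t-1}$ and receive $X_t$. Put $\omega_t=t(t+1)/2$ and $W_t=\omega_t^{-1}\sum_{s\le t}sX_s$. Query $g_t$ at $W_t$ and return $G_t=tg_t$ to the algorithm.

**Theorem 4.** Let $f$ be convex and differentiable on $\mathbb R^{m\times n}$. Suppose that for some $H\succ0$ and all $W,W'$,
$$D_f(W',W):=f(W')-f(W)-\langle\nabla f(W),W'-W\rangle\le\tfrac12\|W'-W\|_H^2 .$$
Under (N), with no knowledge of $H$, $H_0$, $\sigma$ or $T$,
$$\mathbb Ef(W_T)-\min_{\mathcal B}f\le\frac{310\,\Lambda(H)}{T^2}+\frac{20\,\sigma}{\sqrt T}.$$

*Proof.* Let $X^*$ minimize $f$ on $\mathcal B$. Convexity and the identity $t(X_t-W_t)=\omega_{t-1}(W_t-W_{t-1})$ give
$$t\big(f(W_t)-f(X^*)\big)\le t\langle\nabla_t,X_t-X^*\rangle+\omega_{t-1}\big(f(W_{t-1})-f(W_t)-D_f(W_{t-1},W_t)\big).$$
Put $\delta_t=\nabla_t-\nabla_{t-1}$ and $V=\sum_{t=2}^Tt^2\|\delta_t\|^2_{H^{-1}}$. Smooth convex functions satisfy $D_f(W_{t-1},W_t)\ge\frac12\|\delta_t\|^2_{H^{-1}}$, and $\omega_{t-1}\ge t^2/4$ for $t\ge2$. Summing and taking expectations,
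$$\omega_T\,\mathbb E\big[f(W_T)-f(X^*)\big]\le\mathbb E\big[\operatorname{Reg}_T-V/8\big].$$

Write $\Lambda=\Lambda(H)$. We have $G_t-\hat G_t=t(\delta_t+\xi_t-\xi_{t-1})$ and $\|\delta_1\|_*\le\sqrt\Lambda\,\|W_1\|_H\le\Lambda$. Also $3\sum_{t\le T}t^2\le T(T+1)^2$. Theorem 1, (2) and (9) therefore give
$$\mathbb E\operatorname{Reg}_T\le5\Lambda+5\,\mathbb E\sqrt{3\Lambda V}+10\sigma(T+1)\sqrt T .$$
Use $5\sqrt{3\Lambda V}-V/8\le150\Lambda$ and divide by $\omega_T$. ∎

For a convex quadratic, the infimum of the admissible $\Lambda(H)$ is exactly the smoothness constant in the spectral norm. One-sided analyses instead pay $\operatorname{tr}A$ for an $A$ such that $X\mapsto AX$ dominates the Hessian. For $f(X)=\frac12\|Xe_1\|_2^2+\frac12\|X^\top e_1\|_2^2$ on $d\times d$ matrices, our constant is $2$ and the one-sided constant is at least $d$ on either side.

The noise term is optimal for each Gaussian covariance separately.

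**Proposition.** Let the noises be independent copies of a centred Gaussian matrix $\xi$ with any nonzero covariance, and let $w=\mathbb E\|\xi\|_*$. Then (N) holds with $\sigma=2.2\,w$. Every method that makes $T$ queries and outputs a point of $\mathcal B$ has expected error at least $0.29\,w/\sqrt T$ on some linear $f$.

*Proof.* Write $\xi=\sum_iz_iZ_i$ with independent standard Gaussians $z_i$. By (1) and Jensen's inequality, $\rho(Z)\le\sqrt{3\pi/2}\,w<2.2w$. Take an optimal splitting $Z_i=P_i+Q_i$ and set
$$A=\Big(\sum_iP_iP_i^\top\Big)^{1/2}+\delta I,\qquad B=\Big(\sum_iQ_i^\top Q_i\Big)^{1/2}+\delta I,\qquad HX=AX+XB .$$
Then $\Lambda(H)\le\rho(Z)+(m+n)\delta$. The formula $\|Z\|^2_{H^{-1}}=\max_X\{2\langle Z,X\rangle-\|X\|_H^2\}$ gives
$$\mathbb E\|\xi\|^2_{H^{-1}}\le\sum_i\big(\langle P_i,A^{-1}P_i\rangle+\langle Q_i,Q_iB^{-1}\rangle\big)\le\rho(Z).$$
So $H_0=H/\Lambda(H)$ satisfies (N) for small $\delta$.

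For the lower bound, let $f(X)=\langle\mu,X\rangle$, with $\mu$ distributed as $\xi/\sqrt T$. After $T$ queries the posterior mean $\bar\mu$ is distributed as $\xi/\sqrt{2T}$. The average error of any method is therefore at least $\mathbb E\|\mu\|_*-\mathbb E\|\bar\mu\|_*=(1-2^{-1/2})w/\sqrt T$. ∎

### 5.2 Smooth nonconvex problems with weight decay

The next method is the counterpart of AdamW-style Shampoo, with momentum, exponential forgetting and decoupled weight decay $\lambda\ge0$. Start from $W_0$ with $\lambda\|W_0\|\le1$, and set $M_0,A_0,B_0$ to zero. With $g_t$ the oracle's answer at $W_t$, iterate
$$\begin{aligned}Y_t&=\operatorname{Dir}(\beta A_{t-1},\,\beta M_{t-1}+g_{t-1},\,\beta B_{t-1}),&W_t&=(1-\eta\lambda)W_{t-1}-\eta Y_t,\\ (A_t,B_t)&=\operatorname{Upd}(\beta A_{t-1},\,g_t-g_{t-1},\,\beta B_{t-1}),&M_t&=\beta M_{t-1}+g_t .\end{aligned}$$

Let $\operatorname{Gap}(W)=\|\nabla f(W)\|_*+\lambda\langle\nabla f(W),W\rangle$. For $\lambda=0$ this is the nuclear norm of the gradient. For $\lambda>0$ it is nonnegative on the ball $\|W\|\le1/\lambda$, and vanishes exactly at the first-order stationary points of $f$ on that ball.

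**Theorem 5.** Assume (N), $\|\nabla f(W)-\nabla f(W')\|_*\le L\|W-W'\|$ and $f(W_0)-\inf f\le\Delta$, with $L,\Delta>0$. Let $T\ge\max\{2,\sigma^2/(L\Delta),\lambda^2\Delta/L\}$, and set
$$\nu=\max\Big\{2,\ \sigma\sqrt{\tfrac T{L\Delta}}\Big\},\qquad\beta=1-\frac1\nu,\qquad\eta=\frac14\sqrt{\frac\Delta{L\nu T}} .$$
Then $\lambda\|W_t\|\le1$ for all $t$, and
$$\frac1T\sum_{t=0}^{T-1}\mathbb E\operatorname{Gap}(W_t)\le66\max\Big\{\Big(\frac{L\Delta\sigma^2}T\Big)^{1/4},\Big(\frac{L\Delta}T\Big)^{1/2}\Big\}.$$

*Proof.* We have $\eta\lambda\le1$ and $\nu\le T$. Since $\|Y_t\|\le1$, induction gives $\lambda\|W_t\|\le1$ and $\|W_t-W_{t-1}\|\le2\eta$. Thus $\|\nabla_t-\nabla_s\|_*\le2L\eta|t-s|$.

Fix $k\le T$. Under positive scaling of their arguments, $\operatorname{Dir}$ is invariant and $\operatorname{Upd}$ is homogeneous of degree one. So $-Y_1,\dots,-Y_k$ are the plays of the online algorithm on $G_t=\beta^{k-t}g_t$ with guesses $\beta^{k-t}g_{t-1}$. By Theorem 1,
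$$\sum_{t=1}^k\beta^{k-t}\langle g_t,Y_t\rangle\ge\|M_k\|_*-5\rho\big((\beta^{k-t}(g_t-g_{t-1}))_{t\le k}\big).$$
By (9) and $\rho(Z)\le\sum_t\|Z_t\|_*$, the expectation of this $\rho$ is at most $2\sqrt3\,\sigma\sqrt\nu+2L\eta\nu$. Comparing each $\nabla_t$ with $\nabla_k$ and using $\sum_jj\beta^j=\nu(\nu-1)$ gives
$$\mathbb E\|M_k\|_*\ge\sum_{t=1}^k\beta^{k-t}\,\mathbb E\|\nabla_t\|_*-4L\eta\nu(\nu-1)-\sigma\sqrt\nu .$$

Put $z_t=\mathbb E[\|\nabla_t\|_*-\langle\nabla_t,Y_t\rangle]$. Since $Y_t$ is determined before $g_t$ is drawn and $\nu\ge2$, these bounds yield
$$u_k:=\sum_{t=1}^k\beta^{k-t}z_t\le19\sigma\sqrt\nu+7L\eta\nu^2 .$$
We have $\sum_{t\le T}z_t=u_T+\nu^{-1}\sum_{k<T}u_k$, and these coefficients sum to at most $2T/\nu$. Hence
$$\frac1T\sum_tz_t\le\frac{38\sigma}{\sqrt\nu}+14L\eta\nu .$$

Smoothness gives
$$f(W_t)-f(W_{t-1})\le-\eta\langle\nabla_t,Y_t+\lambda W_{t-1}\rangle+2L\eta^2$$
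and $\|\nabla_t\|_*+\lambda\langle\nabla_t,W_{t-1}\rangle\ge\operatorname{Gap}(W_{t-1})-4L\eta$. Summing,
$$\frac1T\sum_{t=0}^{T-1}\mathbb E\operatorname{Gap}(W_t)\le\frac\Delta{\eta T}+17L\eta\nu+\frac{38\sigma}{\sqrt\nu}=\frac{33}4\sqrt{\frac{L\Delta\nu}T}+\frac{38\sigma}{\sqrt\nu}.$$
Substitute the value of $\nu$. ∎

To compare with [1], let $L_F$ and $\sigma_F^2$ be the Frobenius smoothness and variance parameters used there. We may take $L=\min(m,n)L_F$ and $\sigma^2=3\min(m,n)\sigma_F^2$. For $\lambda=0$, Theorem 5 then gives the best-case rate of [1], with $\sqrt{\min(m,n)}$ in place of $\sqrt{m+n}$ and with no lower bound on the preconditioners.

For fixed $\lambda>0$, it gives convergence to stationarity for the constrained problem that [1] conjectures AdamW-style Shampoo solves. Muon-type methods also have constrained guarantees on smooth problems [22], and we claim no separation from them in this setting.

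### 5.3 Nonsmooth nonconvex problems

Let $f$ be Lipschitz and differentiable, with no smoothness assumption, and let $f(W_0)-\inf f\le\Delta$. Suppose the oracle is unbiased and satisfies $\mathbb E\|g\|^2_{H_0^{-1}}\le\Gamma^2$ conditionally, for some $H_0\succ0$ with $\Lambda(H_0)\le1$.

Divide the $T$ rounds into blocks of length $\nu$, and restart the basic algorithm in each block. For a radius $r>0$, set $W_t=W_{t-1}+(r/\nu)X_t$. Let $G_t$ be the oracle's answer at a uniformly random point $V_t$ of the segment $[W_{t-1},W_t]$.

**Theorem 6.** The query points of each block lie within spectral distance $r$ of its starting point. For a uniformly random block $I$,
$$\mathbb E\Big\|\frac1\nu\sum_{t\in I}\nabla f(V_t)\Big\|_*\le\frac{\Delta\nu}{rT}+\frac{10\,\Gamma}{\sqrt\nu}.$$
In particular, $O(\Delta\Gamma^2r^{-1}\alpha^{-3}+\Gamma^2\alpha^{-2})$ queries suffice to make the left side at most $\alpha$, for $0<\alpha\le\Gamma$.

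*Proof.* The first claim follows from $\|X_t\|\le1$. Integration along the segment gives $\mathbb E[f(W_t)-f(W_{t-1})]=(r/\nu)\,\mathbb E\langle G_t,X_t\rangle$. In each block, Theorem 1, (2) and (9) give
$$\mathbb E\sum_{t\in I}\langle G_t,X_t\rangle\le-\mathbb E\Big\|\sum_{t\in I}\nabla f(V_t)\Big\|_*+(1+5\sqrt3)\Gamma\sqrt\nu .$$
Sum over the blocks and divide by $T$. ∎

The nonsmooth guarantees of [6] come from one-sided regret bounds. Here the gradient scale $\Gamma$ is measured by the best full-matrix $H_0$.

## 6. Martingales in the trace class

The space $L^1$ is not UMD. It nevertheless has Garling's one-sided property UMD$^-$ [18] and satisfies the decoupling inequality [19]. Our lemmas give both properties for the trace class $S^1$. We know of no earlier proof of either.

Let $(d_t)$ be adapted to a filtration $(\mathcal F_t)$. A *decoupled copy* of it is a sequence $(e_t)$ that is conditionally independent given $\mathcal F_\infty$ and satisfies $\operatorname{Law}(e_t\mid\mathcal F_\infty)=\operatorname{Law}(d_t\mid\mathcal F_{t-1})$.

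**Theorem 7.** Let $(d_t)_{t\le T}$ be an integrable adapted sequence in $S^1$.

**(a)** If it is a martingale difference sequence and $1\le p<\infty$, then, with $C_p$ depending only on $p$ and with signs independent of $(d_t)$,
$$\mathbb E\max_{k\le T}\Big\|\sum_{t\le k}d_t\Big\|_*^p\le C_p\,\mathbb E\Big\|\sum_t\epsilon_td_t\Big\|_*^p .$$

**(b)** If $(e_t)$ is a decoupled copy, then $\mathbb E\|\sum_td_t\|_*\le19\,\mathbb E\|\sum_te_t\|_*$.

*Proof.* By finite-rank compression and the real representation of complex matrices, it suffices to treat real matrices of a fixed finite size.

(a) Run the basic algorithm on $G_t=d_t$. On every path and for every $k$, Theorem 1 gives
$$\|S_k\|_*\le-\sum_{t\le k}\langle d_t,X_t\rangle+5\rho(d_1,\dots,d_T).$$
The sum on the right is a scalar martingale. For a unit vector $c\in\mathbb R^T$, both $[c_1X_1\ \cdots\ c_TX_T]$ and $[c_1X_1;\dots;c_TX_T]$ have norm at most $1$. Pairing them with an optimal splitting of $(d_t)$ gives $\sum_tc_t\langle d_t,X_t\rangle\le\rho(d)$. So the square function of this martingale is at most $\rho(d)$. The scalar Burkholder–Davis–Gundy inequality, (1) and Jensen's inequality finish the proof.

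(b) First suppose that $(d_t)$ is a martingale difference sequence. Given $\mathcal F_{t-1}$ and $e_1,\dots,e_{t-1}$, the variables $d_t$ and $e_t$ have the same centred conditional law.

Update the factors with $e_t$, but let $S_t=\sum_{s\le t}d_s$. Put $Y_t=\operatorname{Dir}(A_{t-1},S_{t-1},B_{t-1})$ and $\Phi_t=\Phi(A_t,S_t,B_t)$. Lemmas 3 and 4 give
$$\Phi_t-\Phi_{t-1}\le\langle Y_t,d_t\rangle+2h(A_{t-1},d_t,B_{t-1})+3h(A_{t-1},e_t,B_{t-1}).$$
The first term has mean zero, and the two values of $h$ have equal means. By Lemma 6 and (1),
$$\mathbb E\|S_T\|_*\le5\,\mathbb E\rho(e)\le5\sqrt3\,\mathbb E\Big\|\sum_t\epsilon_te_t\Big\|_* .$$

In general, apply this to $d_t-\mu_t$ and $e_t-\mu_t$, where $\mu_t=\mathbb E[d_t\mid\mathcal F_{t-1}]$. Symmetrization and Jensen's inequality, both conditional on $\mathcal F_\infty$, give
$$\mathbb E\Big\|\sum_t\epsilon_t(e_t-\mu_t)\Big\|_*\le2\,\mathbb E\Big\|\sum_te_t\Big\|_*,\qquad\mathbb E\Big\|\sum_t\mu_t\Big\|_*\le\mathbb E\Big\|\sum_te_t\Big\|_* .$$
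The resulting constant is $1+10\sqrt3<19$. ∎

Cox and Veraar [19] show that the decoupling inequality for one exponent $p\in(0,\infty)$ implies it for all of them. So (b) extends to every $p$, with a constant depending on $p$.

## 7. Scope

The positive results concern a new algorithm, computed with exact decompositions. They do not improve the analysis of Algorithm 1 of [1] itself. Theorem 3 concerns classical projected Shampoo and does not cover variants with momentum, forgetting or grafting. We report no experiments, so the practical performance of the method remains to be tested.
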